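# The critical point of thick slabs in high dimensional percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the leading term of the gap between the critical probability of a thick slab and that of $\mathbb Z^d$. The hypotheses are $d>6$ and Hara's asymptotic for the two-point function, which is known for $d\ge 11$. For $2\le k\le d-1$, the gap for $\mathbb Z^k\times\{1,\dots,n\}^{d-k}$ is asymptotic to $(d-k)\pi^2Dn^{-2}$, where $D$ is the amplitude of the squared correlation length. This confirms the prediction of finite-size scaling.

The result comes from a criterion which decides whether a perturbation of critical percolation has an infinite cluster by the sign of the principal eigenvalue of a Schrödinger operator. We also treat edge probabilities $p_c+a|x|^{-2}$. Here the threshold is $a=2(d-4)D$, and just above it there are infinitely many infinite clusters.

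The proofs combine the decoupling at a pivotal edge of Chatterjee, Chinmay, Hanson and Sosoe with a renormalization whose seeds are sets of large capacity.

## 1 Introduction

In Bernoulli bond percolation on a graph, the edges are open independently with probability $p$. The *critical probability* of the graph is the infimum of those $p$ for which an infinite open cluster exists. We write $p_c$ for the critical probability of the nearest-neighbor lattice $\mathbb Z^d$.

Confining the model to a slab raises its critical probability. Grimmett and Marstrand [GM] proved that the increase tends to zero as the thickness $n$ grows, and much of supercritical percolation rests on this fact. Finite-size scaling [FB] predicts more. The increase should be asymptotic to a constant multiple of a power of $n$, and the constant should be universal when lengths are measured in units of the correlation length. Above six dimensions the predicted power is $n^{-2}$.

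We prove this prediction in high dimensions. Throughout the paper we assume that $d>6$ and that
$$\alpha:=\lim_{|x|\to\infty}|x|^{d-2}\,\mathbb P_{p_c}(0\leftrightarrow x)\quad\text{exists in }(0,\infty).\tag{1.1}$$
This holds for $d\ge11$ [H, FH], so our theorems are unconditional in those dimensions.

**Theorem 1.** *Let $2\le k\le d-1$, and let $\Theta\subset\mathbb R^{d-k}$ be a bounded Lipschitz domain with first Dirichlet eigenvalue $\lambda_1(\Theta)$. Then*
$$n^2\Big(p_c\big(\mathbb Z^k\times(n\Theta\cap\mathbb Z^{d-k})\big)-p_c\Big)\longrightarrow D\,\lambda_1(\Theta).$$
*In particular,*
$$p_c\big(\mathbb Z^k\times\{1,\dots,n\}^{d-k}\big)=p_c+\frac{(d-k)\pi^2D+o(1)}{n^2}.$$
*The constant is*
$$D=\frac{\Gamma(d/2-1)}{4\pi^{d/2}\alpha\kappa},\qquad \kappa=\frac{2d\rho}{1-p_c},\tag{1.2}$$
*where $\rho>0$, defined at (3.2), is an avoidance probability for two independent incipient infinite clusters.*

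The constant $D$ has a second description. Define the correlation length for $p<p_c$ by
$$\xi(p)^2=\frac{\sum_x|x|^2\,\mathbb P_p(0\leftrightarrow x)}{2d\sum_x\mathbb P_p(0\leftrightarrow x)}.$$
Then $\xi(p)^2\sim D/(p_c-p)$; see Section 4.2. Hence, if $p_c+\epsilon_n$ is the critical probability of $\mathbb Z^{d-1}\times\{1,\dots,n\}$, the ratio $n/\xi(p_c-\epsilon_n)$ tends to $\pi$.

The lace expansion enters the argument only through (1.1).

## 2 Results: a spectral criterion for percolation

Theorem 1 follows from a statement in which both the domain and the edge probabilities vary on scale $n$. Let $\Omega\subset\mathbb R^d$ be open, and let $V:\mathbb R^d\to\mathbb R$ be bounded and uniformly continuous. By *$(\Omega,V)$-percolation at scale $n$* we mean independent percolation on the graph induced by $n\Omega\cap\mathbb Z^d$ in which $\{u,v\}$ is open with probability
$$p_c+\frac{V(u/n)+V(v/n)}{2n^2}.$$
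Write $\Omega^\delta$ for the open $\delta$-neighborhood of $\Omega$, and set
$$\lambda(\Omega,V)=\inf\Big\{\int D|\nabla f|^2-Vf^2:\ f\in C_c^\infty(\Omega),\ \int f^2=1\Big\}.$$

**Theorem 2.**

1. *Suppose $\lambda(\Omega^\delta,V)>0$ for some $\delta>0$. Then for all large $n$, the expected size of the cluster of any vertex is at most a constant times $n^2$. In particular, there is no infinite cluster.*
2. *Suppose $\lambda(\Omega,V)<0$, that $\Omega$ is connected, and that $\Omega$ and $V$ are invariant under translation by $\mathbf e_1$ and $\mathbf e_2$. Then for all large $n$ there is almost surely an infinite cluster.*

Our last result concerns edge probabilities that decrease to $p_c$ with the distance from the origin. Chayes, Chayes and Durrett [CCD] introduced such models in the plane, and proposed the borderline rate of decay as a model of the incipient infinite cluster. In high dimensions the borderline rate is $|x|^{-2}$. Put $w_*=\frac12\min\{p_c,1-p_c\}$.

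**Theorem 3.** *Let $a>0$ and $w(u)=\min\{a|u|^{-2},w_*\}$. Open each edge $\{u,v\}$ of $\mathbb Z^d$ independently with probability $p_c+\frac12(w(u)+w(v))$. Almost surely:*

1. *if $a<2(d-4)D$, there is no infinite cluster;*
2. *if $a>2(d-4)D$, there is an infinite cluster;*
3. *if $2(d-4)D<a<\frac14(d-2)^2D$, there are infinitely many infinite clusters.*

The interval in part 3 has length $\frac14(d-6)^2D$, and its right endpoint comes from Hardy's inequality. We do not decide the case $a=2(d-4)D$, or the number of infinite clusters when $a\ge\frac14(d-2)^2D$.

### 2.1 Context and Related Work

For general $d\ge 3$, Duminil-Copin, Kozma and Tassion [DKT] bounded the shift of the slab threshold by $C(\log n)^{-1/2}$. The closest result to Theorem 1 is due to Gu, Hutchcroft and Li [GHL]. Assuming (1.1) and $d\ge9$, they prove that the shift lies between $cn^{-2}$ and $Cn^{-2}$, using a renormalization at large multiples of the correlation length. Theorem 1 shows that the limit exists, identifies it, and includes $d=7,8$. We do not use their results.

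The central idea comes from the proof of the Aizenman–Newman $k$-point conjecture by Chatterjee, Chinmay, Hanson and Sosoe [CCHS3]. They close a pivotal edge and treat the cluster on one side as an obstacle for an independent configuration on the other. They then use their incipient infinite cluster (IIC) theorem [CCHS1] to reduce the interaction to a local constant. Sections 6.1 and 7 adapt their switching, truncation and conditioning arguments to measures that are inhomogeneous and locally supercritical.

For constant $p<p_c$, limits of connection probabilities in the critical window appear in [CCHS2, CCHS3]. Blanc-Renaudie and Hutchcroft [BRH] proved the $k$-point conjecture independently and obtained the scaling limit of the critical cluster. Comparing the derivative of the two-point function with its convolution square goes back to Aizenman and Newman [AN].

The exploration in Section 5 follows the scheme of [GM]. Capacities were used in high-dimensional percolation by Asselah, Schapira and Sousi [ASS]. Lemma 6.1 is a percolation version of the correlation gap inequality for submodular functions [ADSY]. The value $2(d-4)D$ is the threshold above which $D\Delta u+a|x|^{-2}u=u^2$ has a positive solution proportional to $|x|^{-2}$; see [GV] for this equation.

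### 2.2 Overview of the proof

**Step 1: Decoupling at a pivotal edge.** Russo's formula writes the derivative of the two-point function as a sum over pivotal edges. Each term is asymptotic to $\rho/(1-p_c)$ times a product of two two-point functions (Lemma 4.2).

**Step 2: Solving a Riccati equation.** The rescaled two-point function therefore nearly solves $X'=XWX$, where $W$ is the change in the potential. The operator $(-D\Delta-V)^{-1}$ solves this equation exactly. The two stay close as long as the latter is bounded (Proposition 4.1), which gives part 1 of Theorem 2.

**Step 3: Amplification.** If $\lambda(\Omega,V)<0$, we lower $V$ until a bounded subdomain is barely subcritical. The diagrammatic bounds still hold there, while the expected cluster size is an arbitrarily large multiple of $n^2$.

**Step 4: Renormalization.** A set of capacity $Kn^4$ with a sprinkled boundary then produces sets of the same capacity nearby (Proposition 5.1). This holds regardless of what has already been explored, so it can be iterated over $\mathbb Z^2$.

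### 2.3 Organization of the paper

Section 3 fixes notation and states the results we quote. Section 4 proves convergence of the two-point function, and Section 5 completes the proofs of Theorems 1 and 2. Sections 6 and 7 contain the lemmas used along the way; their proofs rely only on Section 3 and on each other. Section 8 proves Theorem 3.

## 3 Definitions and Inequalities

Let $\langle x\rangle=(1+|x|^2)^{1/2}$ and $G(x,y)=G(x-y)=\langle x-y\rangle^{2-d}$. Let $B(x;r)=(x+[-r,r]^d)\cap\mathbb Z^d$ and $B(r)=B(0;r)$. For $\Omega\subset\mathbb R^d$, we also write $n\Omega$ for the subgraph of $\mathbb Z^d$ induced by this set.

The cluster of $x$ is $\mathfrak C(x)$, and its cluster inside a set $S$ is $\mathfrak C_S(x)$. A connection *off* $F$ uses no vertex of $F$. Constants $c,C$ depend only on $d$ unless we say otherwise.

**Definition 1.** A *potential* is a function $w:\mathbb Z^d\to[-w_*,w_*]$. Under $\mathbb P_w$ the edges are independent, and $\{u,v\}$ is open with probability $p_{uv}=p_c+\frac12(w(u)+w(v))$. We set
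$$\tau_w^S(x,y)=\mathbb P_w(x\leftrightarrow y\text{ in }S).$$
We omit $S$ when $S=\mathbb Z^d$, and omit $w$ when $w=0$.

We use matrix notation. Thus $\tau f(x)=\sum_y\tau(x,y)f(y)$ and $(\tau w\tau)(x,y)=\sum_u\tau(x,u)w(u)\tau(u,y)$.

**Definition 2.** By [CCHS1, Theorem 1.1], there is a measure $\nu$, the IIC measure, such that for every cylinder event $E$,
$$\lim_{r\to\infty}\ \sup_{J,F}\big|\mathbb P(E\mid 0\leftrightarrow J\text{ off }F)-\nu(E)\big|=0.\tag{3.1}$$
The supremum is over $J,F\subset\mathbb Z^d\setminus B(r)$ for which the conditioning event is nonempty. The cited theorem is stated for arbitrary sequences $(J_r,F_r)$, which is equivalent. It follows that $\nu$ is invariant under the lattice symmetries fixing $0$. We write $\nu_x$ for its translate to $x$.

**Definition 3.** Let $(\omega,\widetilde\omega)$ have law $\nu_0\otimes\nu_{\mathbf e_1}$, and let $\mathfrak C(0)$ be the cluster of $0$ in $\omega$. Then
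$$\rho:=(\nu_0\otimes\nu_{\mathbf e_1})\big(\mathbf e_1\leftrightarrow\infty\text{ in }\widetilde\omega\text{ off }\mathfrak C(0)\big).\tag{3.2}$$
We prove $\rho>0$ in Lemma 4.3, by an argument that does not involve $D$.

### 3.1 Inequalities and Estimates

We use the Harris and BK inequalities and Russo's formula; see [G]. Harris' inequality gives $\tau_w^S(v,y)\le C\tau_w^S(u,y)$ for neighbors $u,v\in S$, and we use this without comment. The BK inequality gives the tree-graph bound
$$\mathbb P_w\big(y,z\in\mathfrak C_S(x)\big)\le\sum_u\tau_w^S(x,u)\tau_w^S(u,y)\tau_w^S(u,z)\tag{3.3}$$
and, for $x\in S$, the Simon–Lieb inequality
$$\tau_w(x,y)\le\tau_w^S(x,y)+\sum_{u\in S,\ v\notin S,\ u\sim v}\tau^S_w(x,u)\,\tau_w(v,y).\tag{3.4}$$

For potentials $w\le w'$ we have
$$\tau^S_{w'}\le\tau^S_w+C\,\tau^S_w(w'-w)\tau^S_{w'},\qquad \tau^S_{w'}\le\tau^S_w+C\,\tau^S_{w'}(w'-w)\tau^S_{w}.\tag{3.5}$$
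To see this, realize $\mathbb P_{w'}$ by adding independent sprinkled edges to a sample of $\mathbb P_w$. Cut a self-avoiding path at its first, respectively last, sprinkled edge, and apply BK.

Finally, if $s,t>0$ and $s+t<d$, then
$$\sum_z\langle x-z\rangle^{s-d}\langle z-y\rangle^{t-d}\le C_{s,t}\langle x-y\rangle^{s+t-d}.\tag{3.6}$$
In particular, for $r\ge1$,
$$\sum_{|z|>r}\sum_{z'}G(z)G(z-z')G(z')\le Cr^{6-d}.\tag{3.7}$$

### 3.2 Two-point function

Assumption (1.1) implies $cG\le\tau\le CG$, and hence the triangle condition. We quote three consequences. Barsky and Aizenman [BA] proved
$$\mathbb P_{p_c+\epsilon}(0\leftrightarrow\infty)\le C\epsilon\qquad(\epsilon\ge0).\tag{3.8}$$
For small $\epsilon>0$, by [HMS] or [PS, Theorem 1.8],
$$\mathbb P_{p_c-\epsilon}(0\leftrightarrow x)\le CG(x)e^{-c\sqrt\epsilon|x|}.\tag{3.9}$$
Panis and Schapira [PS, Theorem 1.4] proved that for every $S\subset\mathbb Z^d$ and $x\in S$,
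$$\sum_{u\in S,\ v\notin S,\ u\sim v}\tau^S(x,u)\le C.\tag{3.10}$$

### 3.3 Capacity and Green operators

Let $g\asymp G$ be the Green function of simple random walk, and let $\operatorname{Cap}$ be the associated capacity of finite sets [LL]. A finite set $F$ carries a measure $\mu$ of mass $\operatorname{Cap}(F)$ with $g\mu\le1$, and
$$\operatorname{Cap}(F)\ge |F|^2\Big/\sum_{x,y\in F}g(x,y).\tag{3.11}$$

A set function $f$ is *submodular* if, for each $O$, the increment $f(F\cup O)-f(F)$ is nonincreasing in $F$ among sets disjoint from $O$. Capacity is increasing and submodular, since it is a limit of normalized hitting probabilities. The same holds for $F\mapsto\min\{\operatorname{Cap}(F\cap F_0),t\}$, for fixed $F_0$ and $t$.

Let $(\mathsf B_t)$ be Brownian motion with generator $D\Delta$, and let $\sigma_U$ be its exit time from $U$. For bounded $V$ define
$$\mathcal G^U_Vf(x)=\mathbf E_x\int_0^{\sigma_U}e^{\int_0^tV(\mathsf B_s)\,ds}f(\mathsf B_t)\,dt,\qquad \mathcal G_V=\mathcal G_V^{\mathbb R^d}.$$
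By (1.2), the kernel of $\mathcal G_0$ is $\kappa\alpha|x-y|^{2-d}$. These operators increase with $U$ and $V$, and satisfy the resolvent identity $\mathcal G_{V'}-\mathcal G_V=\mathcal G_V(V'-V)\mathcal G_{V'}$. For an integral operator we write $\|X\|=\sup_x\int|X(x,y)|\,dy$.

**Lemma 3.1.** *Suppose $\lambda:=\lambda(\Omega^{2\delta},V)>0$. There are $\varepsilon,M_0,A>0$ such that $\|\mathcal G_W\|\le A$ for every bounded $W$ with $W\le V+\varepsilon$ on $\Omega^\delta$ and $W\le-M_0$ elsewhere.*

*Proof.* Take a smooth $0\le\chi\le1$ with bounded gradient, equal to $1$ on $\Omega^\delta$ and supported in $\Omega^{2\delta}$. Let $f\in C_c^\infty(\mathbb R^d)$ and $\eta>0$. Applying the definition of $\lambda$ to $\chi f$ gives
$$(1+\eta)\int D|\nabla f|^2\ge\int_{\Omega^\delta}(V+\lambda)f^2-C'\int_{\mathbb R^d\setminus\Omega^\delta}f^2,$$
with $C'$ independent of $f$. Let $W=V+\lambda/2$ on $\Omega^\delta$ and $W=-M_0$ elsewhere. Choosing $\eta$ small and then $M_0$ large, we obtain $\lambda(\mathbb R^d,W)\ge\lambda/4$.

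The rest is a standard argument [S]. The semigroup $P_t=e^{t(D\Delta+W)}$ has norm at most $e^{-\lambda t/4}$ on $L^2$, and $P_1$ is bounded from $L^2$ to $L^\infty$. Split the constant function $1$ at distance $Lt$ from $x$. For $t\ge1$,
$$P_t1(x)\le C'(Lt)^{d/2}e^{-\lambda t/4}+e^{t\|W\|_\infty}\mathbf P_0(|\mathsf B_t|>Lt).$$
For large $L$ this is integrable in $t$. Monotonicity in $W$ finishes the proof. ∎

## 4 Two-point function scaling

For a potential $w$, put $w^{(n)}(x)=n^2w(\lfloor nx\rfloor)$. Let $T_w$ be the integral operator on $\mathbb R^d$ with kernel
$$T_w(x,y)=\kappa n^{d-2}\tau_w(\lfloor nx\rfloor,\lfloor ny\rfloor).$$

**Proposition 4.1.** *Fix $M,A,\varepsilon>0$. The following hold for all large $n$, uniformly over potentials with $|w|\le Mn^{-2}$.*

1. *Fix also a cube $\Lambda=[-L,L)^d$ with $L\in\mathbb N$. If $w$ is supported in $n\Lambda$ and $\|\mathcal G_{tw^{(n)}}\mathbf 1_\Lambda\|\le A$ for $0\le t\le1$, then $\|(T_w-\mathcal G_{w^{(n)}})\mathbf 1_\Lambda\|\le\varepsilon$.*
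2. *If $w=-Mn^{-2}$ outside a finite set and $\|\mathcal G_{w^{(n)}}\|\le A$, then $\|T_w-\mathcal G_{w^{(n)}}\|\le\varepsilon$.*

*In both cases $\tau_w\le A'G$, where $A'$ depends only on $d$, $M$ and $A$.*

### 4.1 Preliminary steps

The IIC enters through the next lemma, which is proved in Section 6.1.

**Lemma 4.2.** *Fix $A,\varepsilon>0$. The following holds for all $n\ge n_0(A,\varepsilon)$. Let $|w|\le An^{-2}$, with $w\le0$ outside a finite set, and let $\Gamma\subset\mathbb Z^d$. Suppose*
$$\tau_w\le AG,\qquad\sup_{x,z}\sum_{y\in\Gamma+z}\tau_w(x,y)\le An^2.$$
*If $\dot w$ is supported on a finite subset of $\Gamma$ and $|\dot w|\le An^{-2}$, then*
$$\sup_x\sum_{y\in\Gamma}\Big|\frac{d}{dt}\Big|_{t=0}\tau_{w+t\dot w}(x,y)-\kappa\,(\tau_w\dot w\tau_w)(x,y)\Big|\le\varepsilon n^2.$$

We also need a comparison. Let $\Lambda=[-L,L)^d$ and $w=-Mn^{-2}\mathbf 1_{n\Lambda}$, and write $\tau_{-M/n^2}$ for the two-point function of the constant potential $-Mn^{-2}$. For $y\in B(Ln/2)$, (3.5) gives
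$$0\le\tau_w(0,y)-\tau_{-M/n^2}(0,y)\le \frac{CM}{n^2}\sum_{u\notin n\Lambda}G(u)G(u-y)\le CML^{4-d}n^{2-d}.\tag{4.1}$$

**Lemma 4.3.** *We have $\rho>0$.*

*Proof.* Suppose $\rho=0$, so that $\kappa=0$. Take $w$ as in (4.1), with $L\ge2$. Since $\tau_{tw}\le\tau\le CG$, Lemma 4.2 applies along $tw$, $0\le t\le 1$, with $\Gamma=n\Lambda$. It gives
$$\sum_{y\in B(n)}\tau_w(0,y)\ge\sum_{y\in B(n)}\tau(0,y)-o(n^2)\ge cn^2.$$
By (4.1) and (3.9), the left side is at most $C(M^{-1}+ML^{4-d})n^2$. Choosing $M$ and then $L$ large gives a contradiction. ∎

### 4.2 Proof of Proposition 4.1

In case 1 put $w_0=0$. In case 2 put $w_0\equiv-Mn^{-2}$ and $\Lambda=\mathbb R^d$. Set
$$\dot w=w-w_0,\qquad w_t=w_0+t\dot w,\qquad X_t=T_{w_t}\mathbf 1_\Lambda,\qquad Y_t=\mathcal G_{w_t^{(n)}}\mathbf 1_\Lambda .$$
In both cases $\dot w$ has finite support in $n\Lambda$, $|\dot w^{(n)}|\le2M$, and $\|Y_t\|\le A$ on $[0,1]$. The resolvent identity gives $Y_t'=Y_t\dot w^{(n)}Y_t$.

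**Step 1: Reduction to $t=0$.** Assume for now that $\|X_0-Y_0\|\to0$. Only finitely many edge probabilities depend on $t$. Hence $\tau_{w_t}$ is a polynomial in $t$ whose coefficients are bounded by multiples of $\tau_{w_0}$. In particular, $X_t$ is differentiable in norm, and
$$N_t=\sup_{x,y}\tau_{w_t}(x,y)/G(x,y)$$
is bounded on $[0,1]$.

Let $t_*\le1$ be maximal with $\|X_t\|\le A+1$ on $[0,t_*]$. Russo's formula and BK give $|\partial_t\tau_{w_t}|\le C\tau_{w_t}|\dot w|\tau_{w_t}$. Every vertex is at distance at least $|x-y|/2$ from $x$ or from $y$. Bound the corresponding factor by $CN_tG(x,y)$ and sum the other. This yields
$$N_t\le C+CM(A+1)\int_0^tN_s\,ds\qquad(t\le t_*).$$
By Gronwall's inequality, $N_t\le A'$ on $[0,t_*]$.

The hypotheses of Lemma 4.2 now hold on $[0,t_*]$, with $\Gamma=n\Lambda$ and a larger constant. In case 1 the bound for translates of $\Gamma$ follows from $N_t\le A'$, and in case 2 from the definition of $t_*$. Thus $\|X_t'-X_t\dot w^{(n)}X_t\|\le\delta_n$, where $\delta_n\to0$ uniformly in $w$. A second application of Gronwall's inequality gives
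$$\|X_t-Y_t\|\le\big(\|X_0-Y_0\|+\delta_n\big)e^{2M(2A+1)}\qquad(t\le t_*).$$
For large $n$ the right side is less than $\min\{\varepsilon,1\}$. Continuity then forces $t_*=1$, and the conclusions follow.

**Step 2: The initial condition in case 1.** By (1.1), the ratio of the kernels of $T_0$ and $\mathcal G_0$ tends to $1$ uniformly on $\{|x-y|\ge\delta\}$. For $n\ge1/\delta$, both kernels have integral at most $C\delta^2$ over $\{y:|x-y|<\delta\}$. Hence $\|X_0-Y_0\|\to0$, and case 1 is proved.

**Step 3: The initial condition in case 2.** Apply case 1 to $-Mn^{-2}\mathbf 1_{n[-L,L)^d}$, and evaluate the kernels at $x=0$. Use (4.1), together with its continuum analogue given by the resolvent identity. For fixed $r$ and all large $L$ we get
$$\limsup_n\int_{|y|\le r}\big|T_{-M/n^2}(0,y)-\mathcal G_{-M}(0,y)\big|\,dy\le CMr^dL^{4-d}.$$
Let $L\to\infty$, and control $|y|>r$ by (3.9). It follows that
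$$T_{-M/n^2}(0,\cdot)\longrightarrow\mathcal G_{-M}(0,\cdot)\quad\text{in }L^1(\mathbb R^d).\tag{4.2}$$
Translation invariance and the continuity of translations in $L^1$ give $\|X_0-Y_0\|\to0$. ∎

The kernel $\mathcal G_{-1}(0,\cdot)$ has mass $1$ and second moment $2dD$. So (4.2) and (3.9) show that $\xi(p_c-n^{-2})^2\sim Dn^2$. Both sums in the definition of $\xi$ are monotone in $p$, and therefore $\xi(p)^2\sim D/(p_c-p)$.

### 4.3 Subcritical regime

*Proof of Theorem 2, part 1.* Choose $\delta$ with $\lambda(\Omega^{2\delta},V)>0$. Take $\varepsilon,M_0,A$ from Lemma 3.1, and let $M\ge\max\{M_0,\|V\|_\infty\}$. Define $w=n^{-2}V(\cdot/n)$ on $n\Omega\cap B(N)$, and $w=-Mn^{-2}$ elsewhere.

For large $n$, uniform continuity of $V$ shows that Lemma 3.1 applies to $w^{(n)}$. Proposition 4.1 then gives
$$\sum_y\tau_w(x,y)\le(A+1)n^2/\kappa,\qquad\tau_w\le A'G,$$
uniformly in $N$. Letting $N\to\infty$, we obtain both bounds for $(\Omega,V)$-percolation. ∎

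We next consider bounded domains. Call $(U,V,Q,Q')$ *admissible* if:

- $U$ is bounded and open, and $V$ is bounded and uniformly continuous;
- $\lambda(U^\delta,V)>0$ for some $\delta>0$;
- $Q$ and $Q'$ are open balls or annuli whose closures are disjoint and contained in $U$.

**Proposition 4.4.** *Let $(U,V,Q,Q')$ be admissible, and let $\widehat\tau$ be the two-point function of $(U,V)$-percolation at scale $n$. There is $A_1=A_1(U,V)$ such that, for large $n$,*
$$\widehat\tau\le A_1G,\qquad\widehat\tau(x,y)\le CG(x,y)+A_1n^{-2}\langle x-y\rangle^{4-d}.\tag{4.3}$$
*Moreover,*
$$\liminf_{n\to\infty}\ \min_{x\in nQ}\ \frac\kappa{n^2}\sum_{y\in nQ'}\widehat\tau(x,y)\ \ge\ \min_{\overline Q}\,\mathcal G_V^U\mathbf 1_{Q'}.\tag{4.4}$$

It matters later that the constant $C$ in (4.3) does not depend on $U$ or $V$.

*Proof.* The first bound in (4.3) was just proved. The second follows from it and (3.6), by applying (3.5) to the potential and its minimum with $0$.

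For (4.4), let $S=nU$. Fix an open $U_0\supset\overline Q$ and $\delta_1>0$ with $U_0^{3\delta_1}\subset U$. Let $w=n^{-2}V(\cdot/n)$ on $nU_0^{\delta_1}$, and $w=-Mn^{-2}$ elsewhere. For large $M$ we have $\widehat\tau\ge\tau_w^S$. Lemma 3.1 gives $\|\mathcal G_{w^{(n)}}\|\le A$ for large $n$, with $A$ independent of $M$, so Proposition 4.1 applies.

We estimate the last term of (3.4). By the second inequality in (3.5), and (3.10),
$$\sum_{u\in S,\ v\notin S,\ u\sim v}\tau_w^S(x,u)\le C+\frac{C\|V\|_\infty}{n^2}\sum_z\tau_w(x,z)\le A_2,$$
where $A_2$ does not depend on $M$. If $z\notin U$, then $w^{(n)}=-M$ on the ball of radius $\delta_1$ about $z$. Let $\sigma$ be the exit time from that ball. The Markov property gives
$$\mathcal G_{w^{(n)}}1(z)\le M^{-1}+A\,\mathbf E_ze^{-M\sigma}=:\epsilon(M),$$
and $\epsilon(M)\to0$ as $M\to\infty$.

Now fix a compact $Q''\subset Q'$ and $\varep'>0$. Sum (3.4) over $y\in nQ'$ and use Proposition 4.1 on both sides. The left side of (4.4) is then at least
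$$\min_{\overline Q}\,\mathcal G^{U_0}_{V-\varepsilon'}\mathbf 1_{Q''}-A_2\,\epsilon(M).$$
Let $M\to\infty$. Then let $U_0\uparrow U$, $Q''\uparrow Q'$ and $\varepsilon'\downarrow0$. The functions being minimized are continuous and increase to $\mathcal G^U_V\mathbf 1_{Q'}$, so their minima over $\overline Q$ converge. ∎

## 5 Construction of an infinite cluster

### 5.1 Propagation of capacity

Let $S$ be a finite subgraph, $\mathcal R\subset\mathbb Z^d$ a finite set, and $\omega,\zeta$ two configurations on $S$. Define $\mathcal R^+$ to be the union of $\mathcal R$ and all $\omega$-clusters of $S\setminus\mathcal R$ that are joined to $\mathcal R$ by a $\zeta$-open edge of $S$. This set does not depend on the values of $\omega$ on edges touching $\mathcal R$.

**Proposition 5.1.** *There is $c_*=c_*(d)>0$ with the following property. Let $(U,V,Q,Q')$ be admissible, with $\min_{\overline Q}\mathcal G_V^U\mathbf 1_{Q'}>\kappa H>0$, and let $0<b'\le b\le1$.*

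*Let $\omega$ be $(U,V)$-percolation at scale $n$. Let $\zeta$ be an independent percolation on $S=nU$ with parameters $q_e\ge b'n^{-2}$, and with $q_e\ge bn^{-2}$ when $e$ has an endpoint within distance $n/4$ of $nQ$.*

*There are $K_0,n_0$, depending only on $U,V,Q,Q',H,b,b'$, such that if*
$$n\ge n_0,\qquad 0<\eta<1,\qquad K_0\eta^{-2}\le K\le\sqrt n,\qquad\operatorname{Cap}(\mathcal R\cap nQ)\ge Kn^4,$$
*then*
$$\mathbb P\big(\operatorname{Cap}(\mathcal R^+\cap nQ')<c_*bH\eta^2Kn^4\big)\le\eta.$$

*Proof.* The estimates written with $O$ and $o$ may depend on the fixed data, but are uniform in $\eta,K,\mathcal R$. The constants $C_1,C_2$ depend only on $d$.

Take a measure $\mu$ on $\mathcal R\cap nQ$ with mass $Kn^4$ and $g\mu\le1$. Put $s=b\eta/(4C_1)$, with $C_1\ge1$ as in (5.2) below. Let $\Sigma$ contain each vertex $x$ with probability $1-\exp(-sn^{-2}\mu(x))$, independently of everything else. Let $\mathcal Y$ be the union of the $\omega$-clusters in $S$ of the points of $\Sigma$, and write
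$$\mathcal Y'=\mathcal Y\cap nQ',\qquad h(y)=\mathbb P(y\in\mathcal Y)\le\bar h(y):=sn^{-2}\,\widehat\tau\mu(y).$$
We first show that $\mathcal Y'$ has large capacity, and then compare $\mathcal Y$ with $\mathcal R^+$.

**Step 1: First moment.** Split the following sum at distance $r=(Kn^4)^{1/(d-2)}$. Since $d\ge7$ and $K\le\sqrt n$,
$$\sum_y\langle x-y\rangle^{4-d}\mu(y)\le Cr^2+Kn^4r^{4-d}\le Cn^{9/5}=o(n^2).\tag{5.1}$$
Together with (4.3), this gives
$$\bar h\le C_1sn^{-2}\ \text{ everywhere},\qquad \bar h=O(sKn^{4-d})\ \text{ at distance at least }\delta n\text{ from }nQ,\tag{5.2}$$
for each fixed $\delta>0$. Also $\sum_y\bar h(y)=O(sKn^4)$, and $\sum_{y\in nQ'}\bar h(y)\ge sHKn^4$ by (4.4).

Let $Z_y=sn^{-2}\mu(\mathfrak C_S(y))$. Then $h(y)=\mathbb E[1-e^{-Z_y}]$ and $\bar h(y)=\mathbb EZ_y$. By (3.3),
$$\bar h(y)-h(y)\le\mathbb EZ_y^2\le\sum_u\widehat\tau(y,u)\bar h(u)^2.$$
By (3.6) and (5.1), $\sum_u\bar h(u)^2=o(s^2Kn^2)$. Summing over $y$ costs a factor $O(n^2)$. Therefore
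$$m:=\mathbb E|\mathcal Y'|\ge\tfrac12sHKn^4.$$

**Step 2: Variance and energy.** Two paths from $\Sigma$ to $y$ and to $y'$ are either vertex-disjoint or meet. Applying BK to the edges and the indicators of $\Sigma$ gives
$$\mathbb P(y,y'\in\mathcal Y)\le h(y)h(y')+\sum_uh(u)\widehat\tau(u,y)\widehat\tau(u,y').\tag{5.3}$$
Hence $\operatorname{Var}|\mathcal Y'|=O(sKn^8)$, and
$$\mathbb P(|\mathcal Y'|<m/2)=O\big((\eta K)^{-1}\big)\le\eta/8$$
if $K_0$ is large enough.

Next let $\mathcal E=\sum_{y,y'\in\mathcal Y'}g(y,y')$. By (5.2), the first term of (5.3) contributes $m\cdot O(Kn^{6-d})=o(m)$ to $\mathbb E\mathcal E$. The second contributes
$$\sum_uh(u)\nabla(u),\qquad\nabla(u)=\sum_{y,y'\in nQ'}\widehat\tau(u,y)\,g(y,y')\,\widehat\tau(y',u).$$
The terms of $\nabla(u)$ in which $y$ or $y'$ is farther than $\sqrt n$ from $u$ sum to $o(1)$, by (3.7). In the remaining terms, (4.3) gives $\widehat\tau\le CG$ with $C$ depending only on $d$. Thus $\nabla(u)\le C_2$ for all $u$, and $\nabla(u)=o(1)$ when $u$ is farther than $\sqrt n$ from $nQ'$.

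There are $O(n^{d-1/2})$ vertices outside $nQ'$ within distance $\sqrt n$ of it. By (5.2) they contribute $o(m)$. We conclude that $\mathbb E\mathcal E\le2C_2m$.

By Markov's inequality and (3.11), with probability at least $1-\eta/4$,
$$\operatorname{Cap}(\mathcal Y')\ge\frac{(m/2)^2}{16C_2m/\eta}\ge2t,\qquad\text{where } t:=c_*bH\eta^2Kn^4,\quad c_*:=\frac1{2^{10}C_1C_2}.$$

**Step 3: Comparison.** For every edge $e$ of $S$ and each endpoint $x$ of $e$, we have $h(x)\le\frac\eta4q_e$. Near $nQ$ this is the first bound in (5.2). Elsewhere it follows from the second, since $Kn^{4-d}=o(n^{-2})$.

Apply Lemma 6.1 to $f(F)=\min\{\operatorname{Cap}(F\cap nQ'),2t\}$. It gives
$$\mathbb Ef(\mathcal R^+)\ge\frac{1-\eta/4}{1+\eta/4}\,2t\ge(1-\eta/2)\,2t.$$
Markov's inequality for $2t-f(\mathcal R^+)\ge0$ completes the proof. ∎

### 5.2 Proof of Theorems 1 and 2

*Proof of Theorem 2, part 2.* Fix an open ball $Q$ of radius less than $1/2$ with $\overline Q\subset\Omega$. Let $Q'$ range over the four translates $Q\pm\mathbf e_1$, $Q\pm\mathbf e_2$. Choose a bounded connected open set $U_1$, with closure in $\Omega$, that contains the closures of these five balls and has $\lambda(U_1,V)<0$.

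The map $\delta\mapsto\lambda(U_1^\delta,V)$ is monotone. Let $U=U_1^\delta\subset\Omega$ for a small $\delta$ at which it is continuous, and put $\beta=-\lambda(U,V)>0$. Then $(U,V-s,Q,Q')$ is admissible for every $s>\beta$.

Let $\phi>0$ be the normalized principal Dirichlet eigenfunction of $-D\Delta-V$ on $U$, and let $P_t^U$ be the corresponding semigroup. Then $e^{-\beta t}P^U_t\mathbf 1_{Q'}\to\phi\int_{Q'}\phi$ uniformly on $\overline Q$. Consequently
$$\min_{\overline Q}\,\mathcal G^U_{V-s}\mathbf 1_{Q'}\longrightarrow\infty\qquad\text{as }s\downarrow\beta.\tag{5.4}$$

Identify $\mathbb Z^2$ with $\mathbb Z\mathbf e_1+\mathbb Z\mathbf e_2$. We choose the parameters in the following order.

- Let $N_0$ bound the number of sets $U+z$, $z\in\mathbb Z^2$, that contain any one point, and put $b=b'=\min\{1,\beta/N_0\}$.
- Fix $\eta>0$ such that $1-4\eta$ exceeds the site percolation threshold of $\mathbb Z^2$, and put $H=(c_*b\eta^2)^{-1}$.
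- Using (5.4), fix $s>\beta$ such that Proposition 5.1 applies with this $H$ to all four choices of $Q'$.
- Put $K=K_0\eta^{-2}$, and take $n$ large.

Let $\omega$ be $(\Omega,V-s)$-percolation. For $z\in\mathbb Z^2$, let $\zeta^z$ be percolation on $n(U+z)$ with parameter $bn^{-2}$. Take all of these independent. Their union is dominated by $(\Omega,V)$-percolation.

We grow a finite set $\mathcal R$, starting from $\mathcal R_0=nQ\cap\mathbb Z^d$. This set has capacity of order $n^{d-2}$, which exceeds $Kn^4$. To *test* a site $z$ is to replace $\mathcal R$ by $\mathcal R^+$, formed in $n(U+z)$ from $\omega$ and $\zeta^z$. The test *succeeds* if afterwards
$$\operatorname{Cap}\big(\mathcal R\cap n(Q+z')\big)\ge Kn^4\quad\text{for all four neighbors }z'\text{ of }z.$$
We first test $0$. We then repeatedly test the first untested neighbor of a successful site, in a fixed ordering of $\mathbb Z^2$.

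When $z$ is tested, we have $\operatorname{Cap}(\mathcal R\cap n(Q+z))\ge Kn^4$. Every edge whose $\omega$-value has been revealed touches the current $\mathcal R$, and $\zeta^z$ has not been examined. By periodicity and Proposition 5.1, the conditional probability of success given the past is at least $1-4\eta$.

The comparison with site percolation in [GM, Lemma 1] shows that infinitely many tests succeed with positive probability. On that event, infinitely many vertices are connected to the finite set $\mathcal R_0$. The existence of an infinite cluster is a tail event, so it has probability one. ∎

*Proof of Theorem 1.* Take $\Omega=\mathbb R^k\times\Theta$ and $V\equiv t$. Then
$$\lambda(\Omega,V)=D\lambda_1(\Theta)-t,\qquad\lambda(\Omega^\delta,V)=D\lambda_1(\Theta^\delta)-t.$$
Since $\Theta$ is Lipschitz, $\lambda_1(\Theta^\delta)\to\lambda_1(\Theta)$ as $\delta\downarrow0$. By Theorem 2, for large $n$ the slab percolates at $p_c+tn^{-2}$ if $t>D\lambda_1(\Theta)$, and does not if $t<D\lambda_1(\Theta)$. The unit cube has $\lambda_1=(d-k)\pi^2$. ∎

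## 6 Auxiliary Lemmas

### 6.1 Switching and truncation

*Proof of Lemma 4.2.* In this proof, constants may depend on $A$.

**Step 1: Switching.** For a directed edge $(u,v)$, set
$$\Pi(x,u,v,y)=\mathbb P_w(x\leftrightarrow u,\ v\leftrightarrow y,\ u\not\leftrightarrow v).$$
Pivotality of an edge does not depend on its state, so we may close the edge at the cost of a factor $(1-p_{uv})^{-1}$. Russo's formula becomes
$$\frac d{dt}\Big|_{t=0}\tau_{w+t\dot w}(x,y)=\sum_{(u,v)}\frac{\dot w(u)+\dot w(v)}{2(1-p_{uv})}\,\Pi(x,u,v,y).$$
Each vertex lies on $4d$ directed edges, and $p_{uv}\to p_c$ uniformly. It therefore suffices to prove that, uniformly in $x$,
$$\sum_{o\in\Gamma}\ \sum_{(u,v)\ni o}\ \sum_{y\in\Gamma}\big|\Pi(x,u,v,y)-\rho\,\tau_w(x,o)\tau_w(o,y)\big|=o(n^4).\tag{6.1}$$

Fix integers $1\le r<R<L$. By BK, $\Pi\le C\tau_w(x,o)\tau_w(o,y)$. So the terms with $x$ or $y$ in $B(u;L)$ contribute at most $CL^dn^2$, and we discard them.

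Let $\omega,\widetilde\omega$ be independent samples of $\mathbb P_w$, with $\mathfrak C$ denoting clusters in $\omega$. Conditioning on the cluster of $u$ gives
$$\Pi=(\mathbb P_w\otimes\mathbb P_w)\big(x\in\mathfrak C(u),\ v\leftrightarrow y\text{ in }\widetilde\omega\text{ off }\mathfrak C(u)\big).$$

**Step 2: Truncation.** Write $\mathfrak C_R(\cdot)$ for $\omega$-clusters inside $B(u;R)$, and define the cylinder event
$$E_R=\{v\leftrightarrow\partial B(u;R)\text{ in }\widetilde\omega\text{ off }\mathfrak C_R(u)\}.$$
Let $\Pi_R$ be the probability that $x\in\mathfrak C(u)$, that $v\leftrightarrow y$ in $\widetilde\omega$, and that $E_R$ occurs. Then $\Pi\le\Pi_R$. We claim that an outcome counted by $\Pi_R$ but not by $\Pi$ satisfies one of the following.

- **(a)** For some $z\notin B(u;r)$, we have $x,z\in\mathfrak C(u)$, and $\{v\leftrightarrow z\}\circ\{z\leftrightarrow y\}$ occurs in $\widetilde\omega$.
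- **(b)** We have $x\in\mathfrak C(u)$, and $\{B(u;r)\leftrightarrow y\}\circ\{B(u;r)\leftrightarrow\partial B(u;R)\}$ occurs in $\widetilde\omega$.
- **(c)** We have $v\leftrightarrow y$ in $\widetilde\omega$, and $\{B(u;r)\leftrightarrow x\}\circ\{B(u;r)\leftrightarrow\partial B(u;R)\}$ occurs in $\omega$.

Suppose (a) fails. Then every self-avoiding $\widetilde\omega$-path from $v$ to $y$ meets $\mathfrak C(u)$, and does so only inside $B(u;r)$. Take such a path, and let $\gamma$ be its part from the last vertex in $\mathfrak C(u)$ to $y$. Let $\pi$ be a self-avoiding path in $B(u;R)$ realizing $E_R$. If $\pi$ and $\gamma$ are disjoint, then (b) holds.

Otherwise follow $\pi$ until it first meets $\gamma$, and continue along $\gamma$. The resulting path meets $\mathfrak C(u)$ at some $z\in\pi\cap B(u;r)$, and $z\notin\mathfrak C_R(u)$. So $\mathfrak C_R(u)$ and $\mathfrak C_R(z)$ are disjoint, and both reach $\partial B(u;R)$. Follow an $\omega$-path from $x$ until it first meets one of these two clusters, and continue inside that cluster to $B(u;r)$. The other cluster supplies the second connection in (c). This proves the claim.

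By (3.3) and BK, the probability of (a) is at most
$$\sum_{z\notin B(u;r)}\sum_{z'}\tau_w(x,z')\tau_w(z',u)\tau_w(z',z)\tau_w(v,z)\tau_w(z,y).$$
Summing over $y\in\Gamma$ gives a factor $An^2$. Next sum over $o\in\Gamma$, keeping the positions of $u,v,z,z'$ relative to $o$ fixed. This gives another factor $An^2$, by the hypothesis on translates of $\Gamma$. What remains is bounded by (3.7). So (a) contributes at most $Cr^{6-d}n^4$ to (6.1).

By BK, (b) and (c) contribute at most
$$Cr^dn^4\,\sup_u\mathbb P_w\big(B(u;r)\leftrightarrow\partial B(u;R)\big).$$
As $n\to\infty$, the supremum tends to the corresponding critical probability. By (3.8), that probability tends to zero as $R\to\infty$.

**Step 3: Decoupling.** The event $E_R$ is a finite disjoint union of products of cylinder events. Apply Lemma 7.1 to $\omega$ at $u$ and to $\widetilde\omega$ at $v$. If $L$ and $n$ are large, then
$$\frac{\Pi_R}{\tau_w(x,o)\tau_w(o,y)}$$
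is arbitrarily close to $\rho_R:=(\nu_u\otimes\nu_v)(E_R)$, uniformly over the remaining terms. By König's lemma, the events $E_R$ decrease to the event that $v\leftrightarrow\infty$ in $\widetilde\omega$ off $\mathfrak C(u)$. By symmetry, $\rho_R\downarrow\rho$.

The products $\tau_w(x,o)\tau_w(o,y)$ sum to at most $Cn^4$. Choosing $r$, $R$, $L$ and $n$ large, in that order, proves (6.1). ∎

### 6.2 Sprinkling lemma

The next lemma replaces a sparse set of sources inside $\mathcal R$ by a sprinkling of the boundary of $\mathcal R$. It makes no assumption on the shape of $\mathcal R$.

**Lemma 6.1.** *Let $\omega$ and $\zeta$ be independent product configurations on a finite subgraph $S$, and let $q_e$ be the parameters of $\zeta$. Let $\Sigma\subset\mathcal R\cap S$ be an independent random set with independent indicators. Let $\mathcal Y$ be the union of the $\omega$-clusters of its points.*

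*Suppose $\mathbb P(x\in\mathcal Y)\le\eta q_e$ for every edge $e=\{x,y\}$ of $S$ with $x\in\mathcal R$ and $y\notin\mathcal R$. Then every nonnegative increasing submodular $f$ satisfies*
$$\mathbb Ef(\mathcal Y)\le(1+\eta)\,\mathbb Ef(\mathcal R^+).$$

*Proof.* For a nonempty $O\subset S\setminus\mathcal R$, let $\partial_O$ be the set of edges of $S$ between $O$ and $\mathcal R$. Define three events:

- $C_O$: the set $O$ is a cluster of $\omega$ in $S\setminus\mathcal R$;
- $J_O$: some edge of $\partial_O$ is $\zeta$-open;
- $I_O$: some vertex of $\mathcal R$ on an edge of $\partial_O$ is $\omega$-connected to $\Sigma$ in $S\setminus O$.

Let $\mathcal R_O^+$ be defined as $\mathcal R^+$, but in the graph $S\setminus O$. Put $\delta_O=f(\mathcal R_O^+\cup O)-f(\mathcal R_O^+)$. On $C_O$, the set $\mathcal R^+$ equals $\mathcal R_O^+\cup O$ if $J_O$ occurs, and equals $\mathcal R_O^+$ otherwise.

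If $C_O$ occurs and $O$ meets $\mathcal Y$, then $I_O$ occurs: stop a path from $\Sigma$ just before it enters $O$. Monotonicity and submodularity therefore give
$$f(\mathcal Y)\le f(\mathcal R^+)+\sum_O\mathbf 1_{C_O}\mathbf 1_{J_O^c}\mathbf 1_{I_O}\delta_O.$$

The event $C_O$, the event $J_O$, and the pair $(\mathbf 1_{I_O},\delta_O)$ depend on disjoint sets of variables. Moreover $I_O$ is increasing, while $\delta_O$ is decreasing by submodularity. Harris' inequality gives
$$\mathbb E[\mathbf 1_{I_O}\delta_O]\le\eta\sum_{e\in\partial_O}q_e\ \mathbb E\delta_O.$$
Also, $\mathbb P(J_O^c)\sum_{e\in\partial_O}q_e$ is at most the probability that exactly one edge of $\partial_O$ is $\zeta$-open, and hence at most $\mathbb P(J_O)$. Thus
$$\mathbb Ef(\mathcal Y)\le\mathbb Ef(\mathcal R^+)+\eta\,\mathbb E\sum_O\mathbf 1_{C_O\cap J_O}\big(f(\mathcal R^+)-f(\mathcal R^+\setminus O)\big).$$
Add the clusters in the last sum to $\mathcal R$ one at a time. By submodularity, each summand is at most the corresponding increment of $f$. So the sum is at most $f(\mathcal R^+)-f(\mathcal R)\le f(\mathcal R^+)$. ∎

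## 7 Extension of IIC convergence

The limit (3.1) is taken at $p_c$. We need it for all small potentials, with no relation imposed between the size of the potential and the length of the connection.

**Lemma 7.1.** *Let $E$ be a cylinder event and $\varepsilon>0$. There are $L,\eta>0$ such that the following holds. If $x\notin B(L)$, $|w|\le\eta$, and $w\le0$ outside a finite set, then*
$$\big|\mathbb P_w(E\mid0\leftrightarrow x)-\nu(E)\big|\le\varepsilon,\qquad\Big|\frac{\tau_w(v,x)}{\tau_w(0,x)}-1\Big|\le\varepsilon\quad\text{for all }v\sim0.$$

*Proof.* Choose $L$ so that $E$ depends only on edges in $B(L-1)$, and the supremum in (3.1) at radius $L-1$ is at most $\varepsilon/2$.

Let $F$ be the cluster of $x$ in $\mathbb Z^d\setminus B(L)$, which is almost surely finite. Let $J\subset\partial B(L)$ be the set of vertices joined to $F$ by an open edge. The pair $(F,J)$ is determined by the edges touching $F$. Moreover, $0\leftrightarrow x$ if and only if $0\leftrightarrow J$ off $F$. Hence $\mathbb P_w(E\mid0\leftrightarrow x)$ is an average of the quantities $\mathbb P_w(E\mid0\leftrightarrow J\text{ off }F)$, over pairs with $J\neq\varnothing$.

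Let $L'>L$. Outside the event $\{0\leftrightarrow\partial B(L')\}$, the event $\{0\leftrightarrow J\text{ off }F\}$ coincides with its restriction to $B(L')$. So its probabilities under $\mathbb P_w$ and $\mathbb P$ differ by at most
$$2\,\mathbb P\big(0\leftrightarrow\partial B(L')\big)+C\eta(L')^d,$$
and the same is true after intersecting with $E$. Since $F$ avoids $B(L)$, we also have $\mathbb P(0\leftrightarrow J\text{ off }F)\ge p_c^{dL}$. Taking $L'$ large and then $\eta$ small proves the first assertion.

For the second, let $e=\{0,v\}$. Then
$$\tau_w(0,x)\,\mathbb P_w(e\text{ open}\mid0\leftrightarrow x)=\tau_w(v,x)\,\mathbb P_w(e\text{ open}\mid v\leftrightarrow x).$$
By the first assertion and symmetry, both conditional probabilities approach $\nu(e\text{ open})\ge p_c$. Increase $L$ and decrease $\eta$ as needed. ∎

## 8 The inverse-square potential

In this section $w$ is the potential of Theorem 3, and constants may depend on $a$. Write $\psi_s(x)=\langle x\rangle^{-s}$, and let
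$$I_a=\{s:\ a<Ds(d-2-s)\}.$$
This is an open subinterval of $(0,d-2)$, and it is nonempty when $a<\frac14(d-2)^2D$. The relevant continuum identity is
$$\mathcal G_0|\cdot|^{-2-s}=\frac{|\cdot|^{-s}}{Ds(d-2-s)},\qquad0<s<d-2.\tag{8.1}$$

### 8.1 A weighted bound

**Lemma 8.1.** *For $s\in I_a$ and every $x$, we have $\tau_w\psi_{2+s}(x)<\infty$.*

*Proof.* Changing finitely many edge probabilities changes $\tau_w$ by a bounded factor. So it suffices to bound $\tau_{\bar w}\psi_{2+s}(x)$ uniformly in $N$, where
$$\bar w(u)=a|u|^{-2}\mathbf 1_{\{n_0\le|u|\le N\}}$$
and $n_0$ is large. Fix $\ell\ge2$. Given $x$, put $n=\lceil\langle x\rangle\rceil$ and $w^x=\bar w\,\mathbf 1_{\{n/\ell\le|u|\le\ell n\}}$.

We first claim that for $t\in I_a$ and $n_0\ge n_0(\ell,t)$,
$$\tau_{w^x}\psi_{2+t}(x)\le C_t\psi_t(x),\tag{8.2}$$
with $C_t$ independent of $\ell$, $N$ and $x$. By (3.6), $\tau\psi_{2+t}\le C_t\psi_t$. By (3.5), it is then enough to show that $\tau_{w^x}(w^x\psi_t)(x)\le C_tn^{-t}$. This is trivial if $w^x=0$, so we may assume $n\ge n_0/\ell$.

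Fix $a'$ with $a<a'<Dt(d-2-t)$. For large $n$, the function $W=(w^x)^{(n)}$ is at most $a'|\cdot|^{-2}$, and is supported in $\{1/(2\ell)\le|y|\le2\ell\}$. The series $\mathcal G_W=\sum_j(\mathcal G_0W)^j\mathcal G_0$ and (8.1) give
$$\mathcal G_W|\cdot|^{-2-t}\le C_t|\cdot|^{-t}.$$
Let $\Lambda$ be a fixed cube containing the ball of radius $2\ell+1$. The last display bounds $\mathcal G_W\mathbf 1_\Lambda$ on the support of $W$, and the resolvent identity then bounds it everywhere. These bounds depend only on $\ell$ and $t$, so case 1 of Proposition 4.1 applies.

Use it on the function $F(y)=W(y)\,n^t\psi_t(\lfloor ny\rfloor)$. This function is at most $C_t|y|^{-2-t}$, and is bounded in terms of $\ell$ and $t$. For large $n_0$ we obtain
$$\kappa n^t\,\tau_{w^x}(w^x\psi_t)(x)=T_{w^x}F(x/n)\le\mathcal G_WF(x/n)+1\le C_t.$$
This proves (8.2).

Now let $\mathcal N=\sup_x\tau_{\bar w}\psi_{2+s}(x)/\psi_s(x)$. This is finite because $\bar w$ has finite support. By (3.5) and (8.2),
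$$\tau_{\bar w}\psi_{2+s}(x)\le C_s\psi_s(x)+C\mathcal N\,\tau_{w^x}\big((\bar w-w^x)\psi_s\big)(x).$$
Choose $\epsilon>0$ with $s\pm\epsilon\in I_a$. Then
$$(\bar w-w^x)\psi_s\le C\ell^{-\epsilon}\big(n^\epsilon\psi_{2+s+\epsilon}+n^{-\epsilon}\psi_{2+s-\epsilon}\big).$$
Applying (8.2) with $t=s\pm\epsilon$ gives $\mathcal N\le C_s+C_s\ell^{-\epsilon}\mathcal N$. Taking $\ell$ large, and then $n_0$ large, bounds $\mathcal N$ uniformly in $N$. ∎

### 8.2 Proof of Theorem 3

**Part 1.** If $a<2(d-4)D$, then $2\in I_a$, so $I_a$ contains some $s<2$. Obtain $\mathbb P_w$ by sprinkling from the potential $w\mathbf 1_{\{|u|>r\}}$, which is at most $ar^{-2}$. An infinite self-avoiding path uses finitely many sprinkled edges. Cut it at the last one, and apply BK and (3.8). This gives
$$\mathbb P_w(x\leftrightarrow\infty)\le Cr^{-2}\Big(1+\sum_{|y|\le r}\tau_w(x,y)w(y)\Big)\le Cr^{-2}\big(1+r^s\,\tau_w\psi_{2+s}(x)\big).$$
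By Lemma 8.1, the right side tends to zero as $r\to\infty$.

**Part 2.** Choose $a'<a$ with $2(d-4)D<a'<\frac14(d-2)^2D$. Let $\gamma<\gamma'$ be the roots of $D\gamma(d-2-\gamma)=a'$. Then $\gamma>2$ and $\gamma+\gamma'=d-2$. For an integer $\ell\ge8$, put
$$U=\{\tfrac12<|x|<4\ell\},\qquad Q=\{1<|x|<2\},\qquad Q'=\ell Q,\qquad V=a'\min\{|x|^{-2},16\}.$$
By Hardy's inequality, $(U,V,Q,Q')$ is admissible.

The radial solutions of $D\Delta\phi+V\phi=0$ that vanish on the inner and on the outer boundary of $U$ are
$$\phi_1(r)=r^{-\gamma}\big(1-(2r)^{\gamma-\gamma'}\big),\qquad\phi_2(r)=r^{-\gamma'}\big(1-(r/(4\ell))^{\gamma'-\gamma}\big).$$
For $x\in\overline Q$, the usual Wronskian formula gives
$$\mathcal G_V^U\mathbf 1_{Q'}(x)=\frac{\phi_1(|x|)\int_\ell^{2\ell}\phi_2(r)r^{d-1}\,dr}{D(\gamma'-\gamma)\big(1-(8\ell)^{\gamma-\gamma'}\big)}\ge c\,\ell^{2+\gamma}.$$
So Proposition 5.1 applies with $H=c\,\ell^{2+\gamma}$, after decreasing $c$.

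Take $n$ large, and put $n_j=\ell^jn$. Let $\omega$ have potential $a'|u|^{-2}$ on $\bigcup_jn_jU$. Let $\zeta^j$ be percolation on $n_jU$ with parameters
$$q_{uv}=\tfrac14(a-a')\big(|u|^{-2}+|v|^{-2}\big),$$
and take all these configurations independent. No vertex lies in more than two of the sets $n_jU$, so their union is dominated by $\mathbb P_w$.

In Proposition 5.1 we may take $b=\min\{1,(a-a')/18\}$, which does not depend on $\ell$. Since $\gamma>2$, we can fix $\ell$ with
$$\Upsilon:=c_*bH\ell^{-4}\ge8^4.$$

Let $\mathcal R_0$ contain each vertex of $nQ$ with probability $An^{4-d}$, independently of everything else. Let $\mathcal R_{j+1}=\mathcal R_j^+$, formed in $n_jU$ from $\omega$ and $\zeta^j$. With $K_0$ from Proposition 5.1, define
$$k_j=n_j^{-4}\operatorname{Cap}(\mathcal R_j\cap n_jQ),\qquad Z_j=\min\Big\{1,\Big(\frac{K_0}{\min\{k_j,\sqrt{n_j}\}}\Big)^{1/4}\Big\},\qquad z_j=\Big(\frac{K_0}{\sqrt{n_j}}\Big)^{1/4}.$$

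The size of $\mathcal R_0$ is concentrated around a constant multiple of $An^4$. The off-diagonal part of $\sum_{x,y\in\mathcal R_0}g(x,y)$ has mean $O(n^{10-d})=o(n^4)$. By (3.11), $k_0\ge cA$ with probability tending to one. So we can fix $A$ such that $\mathbb EZ_0\le1/32$ and $\sum_jz_j\le1/32$ for all large $n$.

Condition on the first $j$ steps, and suppose $Z_j\le1/4$. As in Section 5.2, the edges needed for the next step are unexamined. Proposition 5.1, with $K=\min\{k_j,\sqrt{n_j}\}$, gives
$$\mathbb P\Big((K_0/k_{j+1})^{1/4}>\Upsilon^{-1/4}\eta^{-1/2}Z_j\Big)\le\eta\qquad(Z_j^2\le\eta<1).$$
Integrating over $\eta$, the conditional expectation of $Z_{j+1}$ is at most
$$Z_j^2+2\Upsilon^{-1/4}Z_j+z_{j+1}\le\tfrac12Z_j+z_{j+1}.$$
Let $J=\inf\{j:Z_j>1/4\}$ and $e_j=\mathbb E[Z_j;J\ge j]$. Then $e_{j+1}\le\frac12e_j+z_{j+1}$, and
$$\mathbb P(J<\infty)\le4\sum_je_j\le8\Big(\mathbb EZ_0+\sum_jz_j\Big)\le\frac12.$$
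On $\{J=\infty\}$, infinitely many vertices are connected to the finite set $\mathcal R_0$. The zero–one law completes the proof of part 2.

**Part 3.** Keep the construction above. Call a vertex outside $\mathcal R_0$ a *head* if a $\zeta^0$-open edge joins it to $\mathcal R_0$. The heads lie in $\{n-1\le|y|\le2n+1\}$, and each vertex is a head with probability at most $C'n^{2-d}$, where $C'$ does not depend on $n$. The set of heads is independent of
$$\omega'=\omega\cup\zeta^1\cup\zeta^2\cup\cdots.$$

For $j\ge1$, the set $n_jU$ is disjoint from $\mathcal R_0$. Hence every vertex of $\bigcup_j\mathcal R_j\setminus\mathcal R_0$ is $\omega'$-connected to a head. On $\{J=\infty\}$, some head therefore lies in an infinite cluster of $\omega'$.

Let $N_n$ count the vertices of $\{n-1\le|y|\le2n+1\}$ that lie in infinite clusters of $\omega'$. Conditioning on $\omega'$ gives
$$\tfrac12\le\mathbb E\min\{1,C'n^{2-d}N_n\},\qquad\text{so}\qquad\mathbb P\big(N_n\ge n^{d-2}/(4C')\big)\ge\tfrac14.$$
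By domination, the same bound holds under $\mathbb P_w$, for all large $n$. With positive probability, the corresponding event then occurs for infinitely many $n$.

Take $s=(d-2)/2$. Since $d>6$, we have $2+s<d-2$. Therefore, with positive probability,
$$\sum_{y\leftrightarrow\infty}\langle y\rangle^{-2-s}=\infty.$$
On the other hand, $s\in I_a$ because $a<\frac14(d-2)^2D$. By Lemma 8.1, almost surely every cluster $\mathfrak C$ satisfies $\sum_{y\in\mathfrak C}\langle y\rangle^{-2-s}<\infty$. So with positive probability there are infinitely many infinite clusters. This is a tail event, and hence has probability one. ∎

## References

[ADSY] S. Agrawal, Y. Ding, A. Saberi and Y. Ye. Price of correlations in stochastic optimization. *Oper. Res.* 60 (2012).

[AN] M. Aizenman and C. M. Newman. Tree graph inequalities and critical behavior in percolation models. *J. Stat. Phys.* 36 (1984).

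[ASS] A. Asselah, B. Schapira and P. Sousi. Capacity in high dimensional percolation. Preprint, 2025.

[BA] D. J. Barsky and M. Aizenman. Percolation critical exponents under the triangle condition. *Ann. Probab.* 19 (1991).

[BRH] A. Blanc-Renaudie and T. Hutchcroft. Super-Brownian limits and the $k$-point function for high-dimensional percolation. arXiv:2607.22387.

[CCD] J. T. Chayes, L. Chayes and R. Durrett. Inhomogeneous percolation problems and incipient infinite clusters. *J. Phys. A* 20 (1987).

[CCHS1] S. Chatterjee, P. Chinmay, J. Hanson and P. Sosoe. Robust construction of the incipient infinite cluster in high dimensional critical percolation. arXiv:2502.10882.

[CCHS2] S. Chatterjee, P. Chinmay, J. Hanson and P. Sosoe. Limiting distribution of the chemical distance in high dimensional critical percolation. Preprint, 2025.

[CCHS3] S. Chatterjee, P. Chinmay, J. Hanson and P. Sosoe. Convergence of $k$-point functions in high dimensional percolation. arXiv:2604.08462.

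[DKT] H. Duminil-Copin, G. Kozma and V. Tassion. Upper bounds on the percolation correlation length. In *In and Out of Equilibrium 3*, Birkhäuser, 2021.

[FB] M. E. Fisher and M. N. Barber. Scaling theory for finite-size effects in the critical region. *Phys. Rev. Lett.* 28 (1972).

[FH] R. Fitzner and R. van der Hofstad. Mean-field behavior for nearest-neighbor percolation in $d>10$. *Electron. J. Probab.* 22 (2017).

[G] G. Grimmett. *Percolation*, 2nd edition. Springer, 1999.

[GHL] C. Gu, T. Hutchcroft and X. Li. Diffusivity and metric exponents for slightly supercritical percolation in high dimensions. arXiv:2611.30115.

[GM] G. R. Grimmett and J. M. Marstrand. The supercritical phase of percolation is well behaved. *Proc. Roy. Soc. London A* 430 (1990).

[GV] B. Guerch and L. Véron. Local properties of stationary solutions of some nonlinear singular Schrödinger equations. *Rev. Mat. Iberoamericana* 7 (1991).

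[H] T. Hara. Decay of correlations in nearest-neighbor self-avoiding walk, percolation, lattice trees and animals. *Ann. Probab.* 36 (2008).

[HMS] T. Hutchcroft, E. Michta and G. Slade. High-dimensional near-critical percolation and the torus plateau. *Ann. Probab.* 51 (2023).

[LL] G. F. Lawler and V. Limic. *Random Walk: A Modern Introduction*. Cambridge University Press, 2010.

[PS] R. Panis and B. Schapira. On reversing the Simon–Lieb inequality in high-dimensional percolation. arXiv:2605.30299.

[S] B. Simon. Schrödinger semigroups. *Bull. Amer. Math. Soc.* 7 (1982).
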